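\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fJ}{\mathfrak J}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\di}{\mathfrak d^{-1}}
\newcommand{\T}{\mathbb T}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bth}{\boldsymbol\theta}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Waring's problem over number fields]{On the asymptotic formula in Waring's problem over number fields}
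\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Hardy--Littlewood asymptotic formula, with a power-saving error term, for sums of eight cubes in an arbitrary number field. Birch's theorem of 1961 requires nine. For $k$th powers we need $k^2-3k+O(\sqrt k)$ summands, whatever the field. Both results rest on a minor arc mean value estimate obtained by averaging over translations and prime dilations of the variable together.
\end{abstract}

\maketitle

\section{Introduction}

Waring's problem was carried over to algebraic number fields by Siegel \cite{Si44,Si45}, who adapted the circle method to count the representations of an algebraic integer as a sum of $k$th powers. The number of summands in his work grows with the degree of the field. Birch \cite{Bi} removed this dependence, and obtained the asymptotic formula with $2^k+1$ summands in every field. K\"orner \cite{Ko} brought Vinogradov's method into the subject, and Wooley \cite[\S15]{Wo19} eventually proved the main conjecture in Vinogradov's mean value theorem over all number fields. A standard application of that theorem gives the asymptotic formula with $k^2+k+1$ summands. Far fewer are needed if one asks only that a representation exist. For this question we refer to recent work of Davidson \cite{Da}, who shows among other things that seven cubes suffice.

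To be precise, let $K$ be a number field of degree $n$ with ring of integers $\cO$, and put $V=K\otimes_\Q\mathbb R$. Fix $k\ge3$, non-zero elements $c_1,\dots,c_s\in\cO$, and a compact convex set $\cB\subset V$ with non-empty interior. For $\nu\in\cO$, let $R(\nu;X)$ be the number of solutions of
\begin{equation}\label{equation}
c_1x_1^k+\dots+c_sx_s^k=\nu
\end{equation}
with $x_i\in\cO\cap X\cB$. The formula in question asserts that, for some $\tau>0$,
\begin{equation}\label{AF}
R(\nu;X)=\fS(\nu)\,\fJ(\nu X^{-k})\,X^{n(s-k)}+O(X^{n(s-k)-\tau})
\end{equation}
uniformly in $\nu$. Here $\fS$ and $\fJ$ are the singular series and singular integral, defined in \eqref{SJ} below. We write $\widetilde G_K(k)$ for the least integer such that \eqref{AF} holds for all $s\ge\widetilde G_K(k)$ and all choices of $c_1,\dots,c_s$ and $\cB$.

The results just described give
\begin{equation}\label{old}
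\widetilde G_K(k)\le\min\{2^k+1,\ k^2+k+1\},
\end{equation}
and we have found nothing stronger on record for a general field. More is known over $\Q$. Vaughan \cite{Va86} obtained the asymptotic formula for eight cubes by a delicate argument that saves a power of $\log X$, and this theorem does not appear to have been extended to general number fields. For larger $k$, Wooley \cite{Wo12} found that translating the variables saves a factor $X$ in mean values over minor arcs. In combination with an idea of Bourgain \cite{Bo}, this gives $\widetilde G_\Q(k)\le k^2-k+O(\sqrt k)$; see \cite[\S14]{Wo19}. For cubes, that method just fails to handle eight variables.

Our aim is to remove the ninth cube from Birch's theorem, and to improve \eqref{old} for higher powers as well.

\begin{theorem}\label{cubes}
For every number field $K$ one has $\widetilde G_K(3)\le8$.
\end{theorem}

\begin{theorem}\label{powers}
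For every number field $K$ one has
\[
\widetilde G_K(k)\le k^2-3k+O(\sqrt k),
\]
with an absolute implied constant. For $4\le k\le10$, the bounds in the first row of the following table hold.
\[
\begin{array}{l|ccccccc}
k&4&5&6&7&8&9&10\\ \hline
\widetilde G_K(k)\le&14&21&31&43&57&73&92\\
\text{the bound \eqref{old}}&17&31&43&57&73&91&111\\
\text{the bound of \cite{Wo19} for }K=\Q&15&23&34&47&61&78&97
\end{array}
\]
\end{theorem}

The main term in \eqref{AF} is a product of local densities, and is positive under the usual solubility conditions. At the end of \S\ref{sec3} we check that, for eight cubes with $c_1=\dots=c_8=1$, one has $\fS(\nu)\gg1$ for every $\nu$ that is a sum of cubes in $\cO$.

The proofs develop the shifting argument of \cite{Wo12}. For exponential sums in two variables that argument was extended by Yeon \cite{Ye}, and by Parsell and Yeon \cite{PY}, who obtain a saving from each of two translations. Our sums have one variable, and the second parameter is the common difference $d$ in a substitution $x=y+dh$. Such substitutions are familiar from the pointwise estimates of Vinogradov, Korobov and Burgess (see \cite[Chapters 8 and 12]{IK}). Here they raise the saving in the mean value from $X^n$ to nearly $X^{5n/4}$ for cubes, and to nearly $X^{2n}$ for large $k$.

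For $\xi\in V$, we write $|\xi|$ for the largest absolute value of $\xi$ at an archimedean place. The parameter $X$ is always large. A statement involving $\eps$ is asserted for every $\eps>0$. Implied constants may depend on $K$, $k$, $s$, $\eps$ and the other fixed data, but not on $X$ or $\nu$.

\section{Mean values over minor arcs}\label{sec2}

Let $\mathfrak d$ be the different of $K$, and put
\[
E(\xi)=\exp(2\pi i\Tr\xi),\qquad \|\xi\|=\min_{z\in\di}|\xi-z|,\qquad \T=V/\di.
\]
We give $\T$ its Haar probability measure. The following standard facts will be used freely.
\begin{itemize}
\item[(i)] Non-zero elements $u\in\cO$ and $z\in\di$ satisfy $|u|\ge1$ and $|z|\gg1$. Also $\|u\xi\|\le|u|\,\|\xi\|$.
\item[(ii)] Multiplication by a non-zero $u\in\cO$ preserves the measure on $\T$. Its kernel $G(u)=u^{-1}\di/\di$ is the dual group of $\cO/u\cO$.
\item[(iii)] A non-zero $m\in\cO$ with $|m|\le X^{O(1)}$ has $O(X^\eps)$ divisors $u\in\cO$ with $|u|\le X^{O(1)}$.
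\end{itemize}

Fix $A\ge1$. A \emph{weight of radius $A$} is a smooth function on $V$, supported in $|x|\le A$, whose partial derivatives of orders $0$ to $n+1$ are bounded by $1$. Given such a weight $w$, we study the normalized sum
\[
f(\alpha)=X^{-n}\sum_{x\in\cO}w(x/X)E(\alpha x^k).
\]
Thus $f(\alpha)\ll1$. All our estimates will be uniform in $w$. We abbreviate
\[
\kappa=k(k+1).
\]

The one deep input is Wooley's theorem \cite[Theorem 15.1 and Corollary 15.2]{Wo19} on systems of polynomials with non-vanishing Wronskian. We need it for $t,\dots,t^{r-1},t^m$ with $1\le r\le m$. In this case it states that the system
\begin{equation}\label{VMVT}
\sum_{i=1}^{r(r+1)/2}(x_i^j-y_i^j)=0\qquad(j=1,\dots,r-1\text{ and }j=m)
\end{equation}
has $O(H^{nr(r+1)/2+\eps})$ solutions $x_i,y_i\in\cO$ with $|x_i|,|y_i|\le H$.

We first recast this as an inequality of large sieve type. Let $A'$ be a constant that is sufficiently large in terms of $A$ and $K$. For $H\ge1$ and $\bth\in\T^r$, define
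\[
g_r(\bth)=\sup_W H^{-n}\Bigl|\sum_{h\in\cO}W(h/H)E(\theta_1h+\dots+\theta_rh^r)\Bigr|,
\]
where $W$ runs over the weights of radius $A'$, and put
\[
\Omega(\bth)=\{\bth'\in\T^r:\ \|\theta_j'-\theta_j\|\le H^{-j}\ \ (1\le j\le r)\}.
\]

\begin{lemma}\label{sieve}
For every finite Borel measure $\mu$ on $\T^r$ one has
\[
\int g_r^{r(r+1)}\,d\mu\ll H^\eps\sup_{\bth}\mu(\Omega(\bth)).
\]
\end{lemma}

\begin{proof}
The Fourier transform of a weight is $O((1+|\xi|)^{-n-1})$, so
\[
g_r(\bth)\ll H^{-n}\int_V\Bigl|\sum_{|h|\le A'H}E(\xi h/H+\theta_1h+\dots+\theta_rh^r)\Bigr|\frac{d\xi}{(1+|\xi|)^{n+1}}.
\]
Minkowski's inequality and the bound for \eqref{VMVT} with $m=r$ therefore give
\begin{equation}\label{gmean}
\int_{\T^r}g_r(\bth)^{r(r+1)}\,d\bth\ll H^{-nr(r+1)/2+\eps}.
\end{equation}
If $|\beta_j|\le H^{-j}$ for all $j$, then $W(t)E(\sum_j\beta_jH^jt^j)$ is a bounded multiple of a weight of radius $A'$. Hence $g_r(\bth')\ll g_r(\bth)$ whenever $\bth\in\Omega(\bth')$. Since $\Omega(\bth')$ has measure $\gg H^{-nr(r+1)/2}$, it follows that
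\[
g_r(\bth')^{r(r+1)}\ll H^{nr(r+1)/2}\int_{\Omega(\bth')}g_r(\bth)^{r(r+1)}\,d\bth.
\]
Now integrate with respect to $d\mu(\bth')$, interchange the integrals, and apply \eqref{gmean}.
\end{proof}

Two estimates for lower moments will be needed in \S\ref{sec3}. The first contains the analogues over $K$ of Hua's lemma and of Bourgain's variant of it \cite{Bo}. Write
\[
t_r=\min\{2^r,\ r(r+1)\}.
\]

\begin{lemma}\label{hua}
For $1\le r\le k$ one has $\int_\T|f(\alpha)|^{t_r}\,d\alpha\ll X^{-nr+\eps}$.
\end{lemma}

\begin{proof}
Classify the solutions of $\sum_{i\le r(r+1)/2}(x_i^k-y_i^k)=0$ with $|x_i|,|y_i|\le AX$ by the values of the corresponding sums of degrees $1,\dots,r-1$. There are $O(X^{nr(r-1)/2})$ classes. By orthogonality none is larger than the class in which all these sums vanish, which is counted by \eqref{VMVT} with $m=k$. So there are $O(X^{nr^2+\eps})$ solutions in all, and this proves the bound with exponent $r(r+1)$.

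For the exponent $2^r$ we use induction, the case $r=1$ having just been treated. When $r<k$, Weyl differencing (as in \cite[Lemma 2.3]{Va97}) gives
\[
|f(\alpha)|^{2^r}\ll X^{-n(r+1)}\sum_{h_1,\dots,h_r,x}a(\mathbf h,x)E(\alpha h_1\cdots h_rP(x;\mathbf h)).
\]
Here the variables are of size $O(X)$, the coefficients $a(\mathbf h,x)$ are bounded, and $P$ has degree $k-r$ in $x$ with constant leading coefficient. The product $h_1\cdots h_rP$ vanishes $O(X^{nr})$ times, and by (iii) it takes each non-zero value $O(X^\eps)$ times. The Fourier coefficients of $|f|^{2^r}$ have absolute sum $O(1)$. Multiplying by $|f|^{2^r}$ and integrating, we thus obtain
\[
\int_\T|f|^{2^{r+1}}\,d\alpha\ll X^{-n}\int_\T|f|^{2^r}\,d\alpha+X^{-n(r+1)+\eps},
\]
which completes the induction.
\end{proof}

For $Q>0$, let $\fM(Q)$ be the set of $\alpha\in\T$ for which some $u\in\cO$ satisfies
\[
0<|u|\le Q\qquad\text{and}\qquad\|k!\,u\alpha\|\le QX^{-k},
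\]
and let $\fm(Q)=\T\setminus\fM(Q)$. Note that $\fM(Q)$ is empty when $Q<1$. Our second estimate is a simple form of Br\"udern's pruning lemma \cite{Br}.

\begin{lemma}\label{second}
For $1\le Q\le X^2$ one has
\[
\int_{\fM(Q)}|f(\alpha)|^2\,d\alpha\ll X^{-nk+\eps}(Q^n+Q^{2n}X^{-n}).
\]
\end{lemma}

\begin{proof}
For fixed $u$, the set on which $\|k!\,u\alpha\|\le QX^{-k}$ has measure $O(Q^nX^{-nk})$ and is invariant under translation by $G(u)$. The integral of $E(\alpha m)$ over this set is therefore zero unless $u\mid m$. By (iii), there are $O(Q^nX^n+X^{2n+\eps})$ triples $(u,x,x')$ with $0<|u|\le Q$, $|x|,|x'|\le AX$ and $u\mid x^k-x'^k$. The lemma follows on expanding $|f|^2$.
\end{proof}

We now introduce the dilations. Fix a real number $\delta$ and an integer $l$ with
\begin{equation}\label{conditions}
1\le l\le k-1,\qquad\frac18\le\delta<\frac l{l+2},\qquad(l+1)\delta<\frac k2-1,
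\end{equation}
and put
\[
D=X^\delta,\qquad H=X/D.
\]
By the prime ideal theorem for the principal class and Dirichlet's unit theorem, there is a set $\cD$ of $\gg D^n/\log D$ pairwise non-associate prime elements of $\cO$, all of whose conjugates have absolute value $\asymp D$. For $d\in\cD$, let
\[
\cY_d=\{y\in\cO:\ |y|\le X,\ d\nmid y\}.
\]
Let $\bth(\alpha;y,d)\in\T^k$ be the vector of non-constant coefficients of $\alpha(y+dh)^k$ as a polynomial in $h$, so that
\[
\theta_j(\alpha;y,d)=\binom kj\alpha y^{k-j}d^j\qquad(1\le j\le k).
\]

It may help to describe the plan before carrying it out. Each pair $(y,d)$ maps $\T$ into $\T^k$, and a large value of $f$ forces $g_k$ to be large at many of the image points. There are about $(XD)^n$ pairs. If all the images were well separated, Lemma \ref{sieve} would save this whole factor. Two things interfere. First, images belonging to different pairs may come close together. We shall see that this forces $dy'-d'y$ to be the denominator of a good approximation to $k!\,\alpha$, which is rare on the minor arcs. Secondly, a single pair does not distinguish between the points of a coset of $G(d)$. This appears to cost all that the dilations gain, but Parseval's identity recovers the loss. When $D>H$ a larger group becomes invisible, and we treat it separately in Lemma \ref{halasz}.

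Both kinds of coincidence are analysed by means of the next lemma.

\begin{lemma}\label{descent}
Let $d\in\cD$, $y\in\cY_d$ and $1\le i\le m\le k$, and suppose that $LDH^{-i}=o(1)$ as $X\to\infty$. If $\xi\in V$ satisfies
\[
\|\xi y^{m-j}d^j\|\ll LH^{-j}\qquad(i\le j\le m),
\]
then $|\xi-z/d^i|\ll LX^{-m}$ for some $z\in\di$.
\end{lemma}

\begin{proof}
Write $\xi y^{m-j}d^j=z_j+e_j$, with $z_j\in\di$ and $|e_j|\ll LH^{-j}$. For $i\le j<m$ we have
\[
|dz_j-yz_{j+1}|=|ye_{j+1}-de_j|\ll LDH^{-j}=o(1),
\]
so $dz_j=yz_{j+1}$ by (i). Hence $d^{m-i}z_i=y^{m-i}z_m$. Since $y$ and $d$ generate the unit ideal, we have $z_m=d^{m-i}z$ with $z\in\di$. Then $\xi-z/d^i=e_m/d^m$. This is $O(LX^{-m})$, because every conjugate of $d$ has absolute value $\gg D$.
\end{proof}

\begin{lemma}\label{main}
Assume \eqref{conditions}. Let $1/2\le Q\le XD$, and let $\fB$ be a Borel subset of $\fm(Q)$. If $\delta<1/2$, put $M=1$. Otherwise, let $M\ge1$ be such that, for every $d\in\cD$, each coset of $G(d^l)$ contains at most $M$ points of $\fB$. Then
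\[
\int_\fB|f(\alpha)|^\kappa\,d\alpha\ll MX^{-nk+\eps}Q^{-n}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: an ideal attached to $\alpha$.} Put $U=CXD^{l+1}$, where $C$ is a sufficiently large constant. Given $\alpha\in V$, call $(u,z)\in\cO\times\di$ an \emph{approximation} if
\[
0<|u|\le U\qquad\text{and}\qquad|k!\,u\alpha-z|\le UX^{-k}.
\]
Any two approximations satisfy $|uz'-u'z|\le2U^2X^{-k}$, which is $o(1)$ by the last condition in \eqref{conditions}. So all of them have the same ratio $\rho=z/u\in K$. Define
\[
\fq(\alpha)=\{u\in\cO:\ u\rho\in\di\},
\]
and put $\fq(\alpha)=\cO$ if there is no approximation. This ideal depends only on the class of $\alpha$ in $\T$. It is non-zero and has norm at most $U^n$, so it is divisible by $O(1)$ elements of $\cD$. Writing $\fB_d=\{\alpha\in\fB:d\nmid\fq(\alpha)\}$, we therefore have
\begin{equation}\label{average}
\int_\fB|f|^\kappa\,d\alpha\ll\frac1{|\cD|}\sum_{d\in\cD}\int_{\fB_d}|f|^\kappa\,d\alpha.
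\end{equation}

\emph{Step 2: passage to progressions.} The sum
\[
F(\alpha;y,d)=H^{-n}\sum_{h\in\cO}w\Bigl(\frac{y+dh}X\Bigr)E(\alpha(y+dh)^k)
\]
depends on $y$ only modulo $d$. When $|y|\le X$, the function $t\mapsto w(y/X+dt/D)$ is a bounded multiple of a weight of radius $A'$, and so
\begin{equation}\label{Fg}
F(\alpha;y,d)\ll g_k(\bth(\alpha;y,d)).
\end{equation}
We have $f(\alpha)=f_d(\alpha)+D^{-n}F(\alpha;0,d)$, where
\[
f_d(\alpha)=D^{-n}\sideset{}{^*}\sum_{y\bmod d}F(\alpha;y,d)
\]
and the asterisk excludes the zero class. Lemma \ref{hua}, with $r=k$ and with $H$ in place of $X$, shows together with (ii) that
\begin{equation}\label{zero}
\int_\T|f-f_d|^\kappa\,d\alpha\ll D^{-n\kappa}H^{-nk+\eps}\ll X^{-nk+\eps}D^{-nk^2}\le X^{-nk+\eps}(XD)^{-n}.
\end{equation}
In the last step we used $\delta\ge1/8$ and $k\ge3$.

For $\gamma\in G(d)$ one has $F(\alpha+\gamma;y,d)=E(\gamma y^k)F(\alpha;y,d)$. The map $y\mapsto y^k$ is at most $k$-to-one modulo $d$, so Parseval's identity and Cauchy's inequality give
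\[
\sum_{\gamma\in G(d)}|f_d(\alpha+\gamma)|^2\ll D^{-n}\sideset{}{^*}\sum_{y\bmod d}|F(\alpha;y,d)|^2.
\]
Raise this to the power $\kappa/2$ and apply H\"older's inequality on the right. Each non-zero class modulo $d$ has $\gg H^n$ representatives in $\cY_d$, so \eqref{Fg} yields
\begin{equation}\label{parseval}
\sum_{\gamma\in G(d)}|f_d(\alpha+\gamma)|^\kappa\ll X^{-n}\sum_{y\in\cY_d}g_k(\bth(\alpha;y,d))^\kappa.
\end{equation}

Choose a Borel set $\fB_d^*\subseteq\fB_d$ containing exactly one point from each coset of the finite group $G(d)$ that meets $\fB_d$. The integral of the left side of \eqref{parseval} over $\fB_d^*$ is at least $\int_{\fB_d}|f_d|^\kappa\,d\alpha$. Define a measure $\mu$ on $\T^k$ by
\[
\mu(\mathcal A)=\sum_{d\in\cD}\sum_{y\in\cY_d}\mes\{\alpha\in\fB_d^*:\ \bth(\alpha;y,d)\in\mathcal A\}.
\]
Then \eqref{average}, \eqref{zero}, \eqref{parseval} and Lemma \ref{sieve} give
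\[
\int_\fB|f|^\kappa\,d\alpha\ll X^\eps(XD)^{-n}\Bigl(X^{-nk}+\sup_{\bth}\mu(\Omega(\bth))\Bigr).
\]
It therefore suffices to prove, for each box $\Omega=\Omega(\bth)$, that
\begin{equation}\label{target}
\mu(\Omega)\ll(XD/Q)^n\cdot MX^{-nk}.
\end{equation}

\emph{Step 3: the number of pairs that contribute.} Fix a triple $(\alpha,y,d)$ with $d\in\cD$, $y\in\cY_d$, $\alpha\in\fB_d^*$ and $\bth(\alpha;y,d)\in\Omega$, and lift $\alpha$ to $V$. (If there is no such triple, then $\mu(\Omega)=0$.) Any other such triple $(\alpha',y',d')$ satisfies
\begin{equation}\label{close}
\|k!(\alpha y^{k-j}d^j-\alpha'y'^{k-j}d'^j)\|\ll H^{-j}\qquad(1\le j\le k).
\end{equation}
Multiply the expression with index $j+1$ by $y'$, multiply the one with index $j$ by $d'$, and subtract. The terms in $\alpha'$ cancel. With $\Delta=dy'-d'y$, we are left with
\[
\|k!\,\alpha\Delta\,y^{k-1-j}d^j\|\ll DH^{-j}\qquad(1\le j\le k-1).
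\]
Since $\delta<l/(l+2)$, we have $D^2H^{-l}=o(1)$. Lemma \ref{descent}, with $L=D$, $i=l$ and $m=k-1$, supplies $z\in\di$ such that
\begin{equation}\label{Delta}
|k!\,\alpha\Delta-z/d^l|\ll DX^{1-k}.
\end{equation}

Suppose that $\Delta\ne0$. As $|\Delta|\ll XD$, the pair $(\Delta d^l,z)$ is an approximation in the sense of Step 1. Hence $z/d^l=\Delta\rho$ and $\Delta d^l\in\fq(\alpha)$. But $d$ is a prime not dividing $\fq(\alpha)$, so in fact $\Delta\in\fq(\alpha)$. Now define a norm on the $n$-dimensional real space $V$ by
\[
N(\xi)=\max\{|\xi|,\ X^k|(k!\,\alpha-\rho)\xi|\}.
\]
By \eqref{Delta} we have $N(\Delta)\ll XD$. On the other hand, every non-zero $u\in\fq(\alpha)$ has $N(u)>Q$, because $\|k!\,u\alpha\|\le|(k!\,\alpha-\rho)u|$ and $\alpha\in\fm(Q)$. The $N$-balls of radius $Q/2$ about the points of $\fq(\alpha)$ are thus disjoint. Comparing volumes, we find that $\Delta$ takes $O((XD/Q)^n)$ values, including zero. The implied constant does not depend on the norm $N$.

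For a given $\Delta$, the congruence $d'y\equiv-\Delta\pmod d$ determines $d'$ modulo $d$. Since $|d'/d|\ll1$, this leaves $O(1)$ choices for $d'$, and each determines $y'$. So $O((XD/Q)^n)$ pairs $(y',d')$ contribute to $\mu(\Omega)$.

\emph{Step 4: the contribution of one pair.} Fix $(y',d')$, and suppose that $\alpha'$ and $\alpha''$ are both mapped into $\Omega$ by this pair. Then
\[
\|k!(\alpha'-\alpha'')y'^{k-j}d'^j\|\ll H^{-j}\qquad(1\le j\le k).
\]
Put $i=1$ if $\delta<1/2$, and $i=l$ otherwise. In both cases $DH^{-i}=o(1)$. Lemma \ref{descent}, with $L=1$ and $m=k$, shows that $\alpha'-\alpha''$ lies within $O(X^{-k})$ of $G(k!\,d'^i)$. This group contains $G(d'^i)$ with index $(k!)^n$. The points mapped into $\Omega$ therefore lie in $O(1)$ sets of the form
\[
\{\alpha_0+\beta+\gamma:\ |\beta|\ll X^{-k},\ \gamma\in G(d'^i)\}.
\]
For each $\beta$, at most $M$ values of $\gamma$ give a point of $\fB_{d'}^*$. This follows from the choice of $\fB_{d'}^*$ when $\delta<1/2$, and from the hypothesis on $M$ otherwise. Integrating over $\beta$, we see that the pair contributes $O(MX^{-nk})$ to $\mu(\Omega)$. Together with Step 3, this proves \eqref{target}.
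\end{proof}

To take $\delta$ close to $1$ we need a bound for $M$. We obtain one by the Hal\'asz--Montgomery method (see \cite[Chapter 9]{IK}). The next lemma is not needed for Theorem \ref{cubes} or for the table.

\begin{lemma}\label{halasz}
Suppose that $l\ge4$, $k\ge9l^2$ and $\delta=1-2/l$. Let $d\in\cD$ and $Z\ge X^{-2n/k}$. Then each coset of $G(d^l)$ contains $O(Z^{-2})$ points at which $|f|\ge Z$.
\end{lemma}

\begin{proof}
Let $y$ run over a complete system of residues modulo $d$ with $|y|\ll D$. Choose a non-negative weight $W$ of radius $A'$ such that $W(h/H)\gg1$ whenever $|y+dh|\le AX$, and put
\[
T(\gamma)=X^{-n}\sum_y\sum_{h\in\cO}W(h/H)E(\gamma(y+dh)^k).
\]
We claim that
\begin{equation}\label{T}
T(\gamma)\ll X^{-n/(2l^2)}\qquad(\gamma\in G(d^l),\ \gamma\ne0).
\end{equation}
There is an integer $r$ with $0\le r\le l-1$ such that $d^r\gamma$ is a non-zero element of $G(d)$. If $r=0$, the sum over $y$ is a Gauss sum over the field $\cO/d\cO$, and $T(\gamma)\ll D^{-n/2}$.

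If $r\ge1$, then $\theta_j(\gamma;y,d)=0$ for $j>r$, and so
\[
T(\gamma)\ll D^{-n}\sum_yg_r\bigl(\theta_1(\gamma;y,d),\dots,\theta_r(\gamma;y,d)\bigr).
\]
Since $d\nmid k!$ and $r<k$, the map $y\mapsto\theta_r(\gamma;y,d)\in G(d)$ is at most $k$-to-one. The points of $G(d)$ are spaced $\gg D^{-1}$ apart, so a ball of radius $H^{-r}$ contains $O(1+D^nH^{-nr})$ of them. H\"older's inequality and Lemma \ref{sieve} now give
\[
|T(\gamma)|^{r(r+1)}\ll X^\eps(D^{-n}+H^{-nr}).
\]
As $D\ge X^{1/2}$, $H=X^{2/l}$ and $r+1\le l$, we obtain \eqref{T} in all cases.

Suppose that $|f(\alpha+\gamma_i)|\ge Z$ for distinct $\gamma_1,\dots,\gamma_J\in G(d^l)$. For suitable complex numbers $\zeta_i$ of modulus $1$, we have
\[
JZ\le X^{-n}\sum_{|x|\le AX}\Bigl|\sum_{i=1}^J\zeta_iE(\gamma_ix^k)\Bigr|.
\]
Cauchy's inequality and \eqref{T} then yield
\[
J^2Z^2\ll\sum_{i,j}|T(\gamma_i-\gamma_j)|\ll J+J^2X^{-n/(2l^2)}.
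\]
Since $Z^2\ge X^{-4n/(9l^2)}$, the last term is $o(J^2Z^2)$. Hence $J\ll Z^{-2}$.
\end{proof}

We summarize these estimates in the form used below. For $b\ge2$ and $1\le\lambda\le2$, call the pair $(b,\lambda)$ \emph{permissible} if
\begin{equation}\label{permissible}
\int_{\fm(Q)}|f(\alpha)|^b\,d\alpha\ll X^{-nk+\eps}Q^{-n}\qquad(1/2\le Q\le X^\lambda).
\end{equation}

\begin{proposition}\label{pairs}
Put $\lambda_3=5/4$, $\lambda_4=4/3$, and $\lambda_k=3/2$ for $k\ge5$. Then $(\kappa,\lambda)$ is permissible whenever $1\le\lambda<\lambda_k$. Moreover, if $l\ge4$ is an integer with $9l^2\le k$, then $(\kappa+2,\,2-2/l)$ is permissible.
\end{proposition}

\begin{proof}
For the first assertion we may assume that $\lambda\ge9/8$. Take $\delta=\lambda-1$, with $l=1$ if $k\le4$ and $l=2$ if $k\ge5$. Then \eqref{conditions} holds and $\delta<1/2$, so Lemma \ref{main} applies with $\fB=\fm(Q)$ and $M=1$.

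For the second, take $\delta=1-2/l$, which again satisfies \eqref{conditions}. The points with $|f|\le X^{-2n/k}$ contribute at most $X^{-2n(k+1)}$ to the integral in \eqref{permissible}, and this is acceptable. The rest of $\fm(Q)$ is covered by $O(\log X)$ sets
\[
\fB=\{\alpha\in\fm(Q):\ Z<|f(\alpha)|\le2Z\},\qquad X^{-2n/k}\le Z\ll1.
\]
By Lemma \ref{halasz}, we may apply Lemma \ref{main} to each with $M\ll Z^{-2}$. The two additional factors of $|f|$ cancel this loss.
\end{proof}

\section{Pruning and the asymptotic formula}\label{sec3}

We first trade the saving in \eqref{permissible} for a smaller exponent, by interpolating with Lemmas \ref{hua} and \ref{second}.

\begin{lemma}\label{pruning}
Let $(b,\lambda)$ be permissible, let $1\le r\le k-1$, and put
\[
p_1=\frac{(k-r)b+\lambda t_r}{k-r+\lambda},\qquad p_2=\frac{(2\lambda-1)b+2\lambda}{3\lambda-1}.
\]
Then for $p\ge\max\{p_1,p_2\}$ one has
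\begin{equation}\label{sharp}
\int_\T|f(\alpha)|^p\,d\alpha\ll X^{-nk+\eps}.
\end{equation}
\end{lemma}

\begin{proof}
By H\"older's inequality, \eqref{permissible} and Lemma \ref{hua},
\[
\int_{\fm(X^\lambda)}|f|^{p_1}\,d\alpha\ll X^\eps\bigl(X^{-n(k+\lambda)}\bigr)^{\frac{k-r}{k-r+\lambda}}\bigl(X^{-nr}\bigr)^{\frac\lambda{k-r+\lambda}}=X^{-nk+\eps}.
\]
The set $\fM(X^\lambda)$ is the union of $O(\log X)$ sets $\mathfrak P(Q)=\fM(Q)\setminus\fM(Q/2)$ with $1\le Q\le X^\lambda$. Since $X\ge Q^{1/\lambda}$ and $\lambda\ge1$, Lemma \ref{second} gives
\[
\int_{\mathfrak P(Q)}|f|^2\,d\alpha\ll X^{-nk+\eps}Q^{n(2-1/\lambda)}.
\]
Also $\mathfrak P(Q)\subseteq\fm(Q/2)$. A second application of H\"older's inequality therefore shows that
\[
\int_{\mathfrak P(Q)}|f|^{p_2}\,d\alpha\ll X^{-nk+\eps}\bigl(Q^{-n}\bigr)^{\frac{2\lambda-1}{3\lambda-1}}\bigl(Q^{n(2-1/\lambda)}\bigr)^{\frac\lambda{3\lambda-1}}=X^{-nk+\eps}.
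\]
As $f\ll1$, the lemma follows.
\end{proof}

We next define the main term. For $\rho\in K/\di$, let $q=q(\rho)$ be its additive order. For a bounded measurable function $w$ of compact support, put
\[
S(\rho)=q^{-n}\sum_{x\in\cO/q\cO}E(\rho x^k),\qquad I_w(\beta)=\int_Vw(x)E(\beta x^k)\,dx,
\]
and
\[
\mathcal S(\rho)=\prod_{i=1}^sS(c_i\rho),\qquad\mathcal I_w(\beta)=\prod_{i=1}^sI_w(c_i\beta).
\]
The measures $dx$ and $d\beta$ on $V$ are normalized so that $\cO$ and $\di$, respectively, have covolume $1$. We then set
\begin{equation}\label{SJ}
\fS(\nu)=\sum_{\rho\in K/\di}\mathcal S(\rho)E(-\rho\nu),\qquad\fJ_w(\xi)=\int_V\mathcal I_w(\beta)E(-\beta\xi)\,d\beta,
\end{equation}
and write $\fJ$ for $\fJ_w$ when $w$ is the indicator function of $\cB$.

\begin{lemma}\label{endgame}
Suppose that \eqref{sharp} holds, uniformly for weights of any fixed radius, and that $s>\max\{p,k\}$. Then $\fS$ and $\fJ$ converge absolutely, and \eqref{AF} holds.
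\end{lemma}

\begin{proof}
In this proof $\eta$ denotes a positive constant, which may decrease from line to line. Let $w$ be a weight, and let $R_w(\nu)$ count the solutions of \eqref{equation} with multiplicity $\prod_iw(x_i/X)$. With $\mathcal F(\alpha)=\prod_if(c_i\alpha)$, orthogonality gives
\[
R_w(\nu)=X^{ns}\int_\T\mathcal F(\alpha)E(-\alpha\nu)\,d\alpha.
\]
For $1\le P\le X$, let $\fN(P)$ be the set of points $\rho+X^{-k}\beta\in\T$ with $q(\rho)\le P$ and $|\beta|\le P$.

We begin by showing that
\begin{equation}\label{weyl}
f(c_1\alpha)\ll X^\eps P^{-\eta}\qquad(\alpha\notin\fN(P)).
\end{equation}
The $k$th powers span $K$ over $\Q$, so there are $v_1,\dots,v_n\in\cO$ whose $k$th powers form a basis. Put $a_j=\Tr(c_1\alpha v_j^k)$ and $P_0=cP^{1/n}$, where $c>0$ is a small constant. We may assume that $P_0\ge1$. By Dirichlet's theorem there are reduced fractions $b_j/q_j$ with $q_j\le X^k/P_0$ and $|q_ja_j-b_j|\le P_0X^{-k}$. If every $q_j$ were at most $P_0$, then solving for $\alpha$ would place it in $\fN(P)$. So $q_j>P_0$ for some $j$. Split the sum defining $f(c_1\alpha)$ into $O(X^{n-1})$ progressions $y+v_j\mathbb Z$. On each of them the phase is a real polynomial of degree $k$ with leading coefficient $a_j$. Partial summation and Weyl's inequality \cite[Lemma 2.4]{Va97} give $f(c_1\alpha)\ll X^\eps P_0^{-2^{1-k}}$, which proves \eqref{weyl}.

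By (ii), \eqref{sharp} and H\"older's inequality, we have $\int_\T|\mathcal F|^{p/s}\,d\alpha\ll X^{-nk+\eps}$. Since $s>p$, it follows from \eqref{weyl} that
\begin{equation}\label{minor}
\int_{\T\setminus\fN(P)}|\mathcal F(\alpha)|\,d\alpha\ll X^{-nk+\eps}P^{-\eta}.
\end{equation}

From now on let $X=P^{2n+4}$. The arcs making up $\fN(P)$ are then disjoint, and their total measure is $O(P^{2n+1}X^{-nk})$. On these arcs, sorting $x$ into classes modulo $q(\rho)$ and comparing each sum with an integral gives
\begin{equation}\label{approx}
\mathcal F(\rho+X^{-k}\beta)=\mathcal S(\rho)\mathcal I_w(\beta)+O(P^2/X).
\end{equation}
The error term integrates to $O(P^{-1}X^{-nk})$. Applying \eqref{approx} on $\fN(P)\setminus\fN(P/2)$, and then \eqref{minor} with $P/2$ in place of $P$, we find that
\[
\mathop{\sum\int}_{P/2<\max\{q(\rho),|\beta|\}\le P}|\mathcal S(\rho)\mathcal I_w(\beta)|\,d\beta\ll P^{-\eta}.
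\]
This inequality does not involve $X$, and it holds for every large $P$. On summing it over dyadic values of $P$, for a weight with $I_w(0)\ne0$, we see that $\sum_\rho|\mathcal S(\rho)|<\infty$. The same summation bounds the error made in completing the sum and integral that arise from $\fN(P)$. Thus \eqref{minor} and \eqref{approx} give
\begin{equation}\label{weighted}
R_w(\nu)=X^{n(s-k)}\bigl(\fS(\nu)\fJ_w(\nu X^{-k})+O(X^{-\eta})\bigr),
\end{equation}
uniformly in $\nu$ and $w$.

It remains to remove the weight. We control the singular integral by the Hausdorff--Young inequality, as in \cite[\S2]{Da}. Let $\phi$ be measurable and supported in $|x|\le A$, with $|\phi|\le1$. Then $I_\phi$ is the Fourier transform of the image of $\phi(x)\,dx$ under $x\mapsto x^k$. This map has bounded multiplicity and Jacobian $k^n|\Nm x|^{k-1}$. With $s'=s/(s-1)$, we deduce that
\[
\|I_\phi\|_{L^s}^{s'}\ll\int_V|\phi(x)|^{s'}|\Nm x|^{-(k-1)/(s-1)}\,dx\ll\bigl(\mes\{\phi\ne0\}\bigr)^\eta.
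\]
The last step follows from H\"older's inequality, since $s>k$. In particular, $\fJ$ converges absolutely.

Take $A$ large in terms of $\cB$. For $0<\omega<1$, choose smooth functions with $0\le w^-\le1_\cB\le w^+\le1$ that differ only within distance $\omega$ of the boundary of $\cB$, and such that $\omega^{n+1}w^\pm$ are bounded multiples of weights. As $\cB$ is convex, they differ on a set of measure $O(\omega)$. The last display and H\"older's inequality then give $\fJ_{w^\pm}=\fJ+O(\omega^\eta)$ uniformly. Since $R_{w^-}(\nu)\le R(\nu;X)\le R_{w^+}(\nu)$, we conclude from \eqref{weighted} that
\[
X^{-n(s-k)}R(\nu;X)=\fS(\nu)\fJ(\nu X^{-k})+O\bigl(\omega^\eta+\omega^{-s(n+1)}X^{-\eta}\bigr).
\]
Taking $\omega$ to be a small negative power of $X$ proves \eqref{AF}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{cubes} and \ref{powers}]
By Lemmas \ref{pruning} and \ref{endgame}, the formula \eqref{AF} holds as soon as $s>\max\{p_1,p_2,k\}$ for some permissible pair and some $r$. For $3\le k\le10$ we take the pair $(\kappa,\lambda)$ from Proposition \ref{pairs}, and let $\lambda$ increase to $\lambda_k$. The choices of $r$ and the limiting values of $p_1$ and $p_2$ are as follows.
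\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccccccc}
k&3&4&5&6&7&8&9&10\\ \hline
r&2&3&3&3&4&4&4&4\\
p_1&\frac{68}9&\frac{92}7&\frac{144}7&\frac{92}3&\frac{128}3&\frac{624}{11}&\frac{948}{13}&\frac{456}5\\
p_2&\frac{82}{11}&12&18&\frac{174}7&\frac{230}7&42&\frac{366}7&\frac{446}7
\end{array}
\]
Both entries in the first column are less than $8$, and this proves Theorem \ref{cubes}. The other columns give the table in Theorem \ref{powers}.

For large $k$, put $l=\lfloor\sqrt k/3\rfloor$, and take $(b,\lambda)=(\kappa+2,\,2-2/l)$ and $r=k-l$. Then $p_2\le\frac35b+1$. Moreover $b-t_r\ge l(2k-l)$ and $\lambda l/(l+\lambda)\ge2-6/l$, so that
\[
p_1=b-\frac{\lambda(b-t_r)}{l+\lambda}\le k^2+k+2-\Bigl(2-\frac6l\Bigr)(2k-l)=k^2-3k+O(\sqrt k).
\]
The remaining bounded range of $k$ is covered by Lemma \ref{hua} with $r=k$ and Lemma \ref{endgame}. None of these exponents depends on $K$, so Theorem \ref{powers} follows.
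\end{proof}

We close by examining the singular series. Absolute convergence and the Chinese remainder theorem give $\fS(\nu)=\prod_\fp\sigma_\fp(\nu)$. Here $\sigma_\fp$ is the $\fp$-adic density of solutions of \eqref{equation}. It is continuous on $\cO_\fp$, and $\sum_\fp\sup|\sigma_\fp-1|<\infty$. By Hensel's lemma, $\sigma_\fp(\nu)>0$ whenever \eqref{equation} has a non-zero solution in $\cO_\fp^s$.

Now take $k=3$, $s=8$ and $c_1=\dots=c_8=1$, and let $\nu$ be a sum of cubes in $\cO_\fp$. If $\fp\nmid2$, then $\nu$ is congruent to a cube modulo $6$, so for some $a,x\in\cO_\fp$ we have
\[
\nu=a^3+6x=a^3+(x+1)^3+(x-1)^3+(-x)^3+(-x)^3.
\]
If $\fp\mid2$, then $\nu$ is a sum of three cubes in the residue field, because the non-zero cubes form a subgroup of index at most $3$. We may append $1^3+(-1)^3$ and lift. In both cases $\sigma_\fp(\nu)>0$. The sums of cubes form an additive subgroup of $\cO_\fp$ containing $6\cO_\fp$, hence a compact set, on which $\sigma_\fp$ is bounded away from zero. Therefore $\fS(\nu)\gg1$ uniformly over all $\nu$ that are sums of cubes in $\cO$.

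\end{document}
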